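\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Br}{Br}
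\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{Primes of trace zero for abelian surfaces with real multiplication over number fields of odd degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be an abelian surface over a number field of odd degree, with real multiplication by $\Q(\sqrt D)$, where $D$ is squarefree. We show that the trace of Frobenius of $A$ vanishes at infinitely many primes. When $D$ is composite, nothing is assumed about the reduction of $A$, its polarizations or its Galois images. When $D$ is prime, we exclude one local type at the places above $D$. For the square of an elliptic curve, the statement is a theorem of Elkies.
\let\thefootnote\relax\footnotetext{Keywords: Abelian surfaces, real multiplication, Lang--Trotter conjecture, Hilbert modular surfaces, Hilbert reciprocity.}
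\end{abstract}

\section{Introduction}

Let $A$ be an abelian surface over a number field $K$, and let $F=\Q(\sqrt D)$ with $D>1$ squarefree. Suppose that $A$ has real multiplication by $F$, by which we mean that $F$ embeds in $\End_K(A)\otimes\Q$. Let $v$ be a prime of good reduction, of norm $Nv$. The Frobenius at $v$ acts $F$-linearly on the rational Tate modules of $A$, with characteristic polynomial
\[
Y^2-a_vY+Nv,\qquad a_v\in F.
\]
Its usual trace is the integer $\Tr_{F/\Q}(a_v)$.

\begin{definition}
A prime $v$ of good reduction is a \textbf{prime of trace zero} for $A$ if $\Tr_{F/\Q}(a_v)=0$.
\end{definition}

For the Jacobian of a curve with good reduction at $v$, this says that the reduced curve has exactly $Nv+1$ points. The heuristic of Lang and Trotter \cite{LT} suggests that the number of such primes of norm at most $x$ should in general have order $\sqrt x/\log x$; see \cite{CDSS} for the corresponding conjecture on generic abelian varieties. In general these primes have density zero, so Chebotarev's theorem does not produce them, and the first problem is to show that there are infinitely many.

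In dimension one, this problem was solved by Elkies.

\begin{theorem}[Elkies, 1987, \cite{Elkies1}]\label{elkies}
An elliptic curve over a number field of odd degree has infinitely many supersingular primes.
\end{theorem}

Elkies later treated all number fields with a real place \cite{Elkies2}. His method was adapted to certain other modular and Shimura curves, for instance by Jao \cite{Jao} and by Baba and Granath \cite{BG}. In these works the moduli space is a curve of genus zero, and its CM divisors are analysed explicitly.

For moduli spaces of dimension two, primes with extra endomorphisms have been produced by Arakelov theory.

\begin{theorem}[Charles, 2018, \cite{Charles}]
Two elliptic curves over a number field have geometrically isogenous reductions at infinitely many primes.
\end{theorem}

\begin{theorem}[Shankar and Tang, 2020, \cite{ST}]\label{st}
An abelian surface with real multiplication over a number field is geometrically isogenous to the square of an elliptic curve modulo infinitely many primes.
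\end{theorem}

Every prime of trace zero satisfies the conclusion of Theorem \ref{st}. The converse is false: a prime with $a_v\in\Z\setminus\{0\}$ satisfies it too. The difference lies in the action of Frobenius on the extra endomorphisms, which the height arguments do not control.

In this paper we produce primes of trace zero. One local type has to be set aside.

\begin{definition}\label{exc}
A finite place $v$ of $K$ is \textbf{exceptional} if all of the following hold:
\begin{itemize}
\item $D$ is a prime $p$, and $v$ divides $p$;
\item $A$ has potentially good supersingular reduction at $v$;
\item an open subgroup of $\Gal(\overline K_v/K_v)$ stabilizes an $F\otimes\Q_p$-line in the rational $p$-adic Tate module of $A$.
\end{itemize}
\end{definition}

\begin{theorem}\label{Thm1}
Let $K$ be a number field of odd degree and let $A/K$ be an abelian surface with real multiplication by $\Q(\sqrt D)$. Assume that no place of $K$ is exceptional, as is always the case when $D$ is composite. Then $A$ has infinitely many primes of trace zero.
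\end{theorem}

Over $\Q$, the hypothesis can be checked on the conductor.

\begin{theorem}\label{Thm2}
Let $f$ be a newform of weight $2$ on $\Gamma_0(N)$ whose coefficient field $F$ is quadratic. If the discriminant of $F$ is a power of a prime $p$, assume that $p^2\nmid N$. Then $\Tr_{F/\Q}(a_q(f))=0$ for infinitely many primes $q$.
\end{theorem}

\begin{remark}
The square of any elliptic curve has real multiplication by $\Q(\sqrt6)$. So Theorem \ref{Thm1} contains Theorem \ref{elkies}.
\end{remark}

\begin{remark}
We do not expect either restriction in Theorem \ref{Thm1} to be necessary for the existence of such primes over fields with a real place, but we have not been able to remove them. The absence of exceptional places is needed for Lemma \ref{sslemma}. The parity of $[K:\Q]$ is used only in Lemma \ref{jumps}, where it prevents the real places from cancelling one another. Our proof gives no lower bound for the number of primes of trace zero up to $x$.
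\end{remark}

Section \ref{prel} introduces the Hilbert modular surface through $A$, its Hecke operators and its special divisors. In Section \ref{structure} we write down a reciprocity law and describe how it will be used. Its local terms are studied in Sections \ref{good}, \ref{bad} and \ref{real}, which treat the good primes, the bad primes and the real places. Theorems \ref{Thm1} and \ref{Thm2} are proved in Sections \ref{pf1} and \ref{pf2}.

\section{Preliminaries}\label{prel}

Until the end of Section \ref{pf1}, we work under the hypotheses of Theorem \ref{Thm1}. Let $\OO$ be the ring of integers of $F$, let $z\mapsto z'$ be the conjugation of $F$, and put $G_K=\Gal(\overline K/K)$. For each place $v$ we fix an embedding $\overline K\subset\overline K_v$, with decomposition group $G_v$. If $v$ is finite, $p_v$ is its residue characteristic.

After an isogeny, we may assume that $\OO$ acts on $A$. If $\lambda_0$ is a polarization and $s$ is the endomorphism $\sqrt D$, then $\lambda=D\lambda_0+s^\vee\lambda_0s$ is an $\OO$-linear polarization. We fix it.

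\subsection{Special endomorphisms}

Let $\Lambda_q$ be the $q$-adic Tate module of $A$ and let $H_q=\Lambda_q\otimes\Q$. The Weil pairing on $H_q$ has the form $\psi=\Tr_{F/\Q}\circ\,\psi_F$, with $\psi_F$ alternating and $F$-bilinear.

\begin{definition}
Let $V_q$ be the space of endomorphisms $u$ of $H_q$ that are self-adjoint for $\psi$ and satisfy $uz=z'u$ for all $z\in F$. Put $L_q=V_q\cap\End(\Lambda_q)$. Likewise, an endomorphism of a polarized abelian surface with an action of $\OO$ is \textbf{special} if it is fixed by the Rosati involution and satisfies $uz=z'u$ for all $z\in\OO$.
\end{definition}

Choose a basis with $\psi_F(e_1,e_2)=1$. A direct computation shows that the elements of $V_q$ are the semilinear maps $u=(z,a,b)$ given by
\begin{equation}\label{coord}
ue_1=ze_1+a\sqrt D\,e_2,\qquad ue_2=-\frac b{\sqrt D}\,e_1+z'e_2,
\end{equation}
with $z\in F\otimes\Q_q$ and $a,b\in\Q_q$, and that $u^2$ is the scalar
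\[
Q(u)=zz'+ab.
\]
The group $G_K$ acts on $L_q$ by the isometries $\sigma\cdot u=\sigma u\sigma^{-1}$. For an integer $N$, we write $L/N=\prod_qL_q/NL_q$ and view it inside $\End(A[N])$. A vector $\mu$ is \textbf{isotropic} if $\mu\ne0$ and $Q(\mu)=0$. We say that $\sigma$ \textbf{reverses} $\mu$ if $\sigma\cdot\mu=-\mu$.

\begin{lemma}\label{modq}
Let $q$ be a prime not dividing $2D\deg\lambda$.
\begin{enumerate}
\item If $q$ is inert in $F$, then $Q$ does not vanish identically on any plane of $L/q$.
\item Suppose that $q\OO=\fq\fq'$ and that $\sigma\in G_K$ reverses an isotropic vector of $L/q$. Then there is $a\in\F_q^\times$ such that $a$ is an eigenvalue of $\sigma$ on $A[\fq]$ and $-a$ is an eigenvalue of $\sigma$ on $A[\fq']$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may take $e_1,e_2$ to be a basis of $\Lambda_q$. In the first case, $L/q$ is the sum of an anisotropic plane and a hyperbolic plane, so it has Witt index one. In the second case, a vector $\mu$ consists of a map $A[\fq]\to A[\fq']$ and its adjoint. If $\mu$ is isotropic, this map has rank one. It then gives an isomorphism from a quotient line of $A[\fq]$ onto a line of $A[\fq']$, and this isomorphism anticommutes with $\sigma$.
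\end{proof}

\begin{lemma}\label{frob}
Let $v$ be a prime of good reduction, with Frobenius $\pi$, and let $q\neq p_v$. Then $\pi$ is semisimple on $V_q$. Its characteristic polynomial on $V_q$ is rational and independent of $q$, with roots of the form $\theta_1^{\pm1},\theta_2^{\pm1}$. Moreover:
\begin{enumerate}
\item if $-1$ is one of these roots, then $v$ has trace zero;
\item if a power of $\pi$ acts on $V_q$ as $-1$, then $D=p_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\overline\Q_q$, the space $H_q$ is the sum of two eigenspaces $H^{(1)},H^{(2)}$ for $F$, and $V_q$ becomes $\Hom(H^{(1)},H^{(2)})$. Frobenius is semisimple on $H^{(1)}$ and $H^{(2)}$. Its eigenvalues $\alpha_1,\alpha_2$ and $\beta_1,\beta_2$ on these spaces satisfy
\[
\alpha_1+\alpha_2=a_v,\qquad\beta_1+\beta_2=a_v',\qquad\alpha_1\alpha_2=\beta_1\beta_2=Nv.
\]
The eigenvalues on $V_q$ are the four ratios $\beta_j/\alpha_i$, which gives the first assertions. If one ratio is $-1$, then $\{\beta_1,\beta_2\}=\{-\alpha_1,-\alpha_2\}$, so $a_v'=-a_v$. If all the ratios have $k$-th power $-1$, then $\gamma=\alpha_1^k=\frac12(\alpha_1^k+\alpha_2^k)$ lies in $F$ and satisfies $\gamma'=-\gamma$ and $\gamma^2=Nv^k$. Hence $D=p_v$.
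\end{proof}

\subsection{Some fixed data}

We fix distinct primes $q_1,q_2>5$ that are inert in $F$, do not divide $\deg\lambda$, and satisfy
\[
q_1\equiv3\pmod4,\qquad q_2\equiv2\pmod 3.
\]
They exist because $F$ is real. Put $n=q_1q_2$, and let $\Omega\subset L/n$ be the set of vectors that are isotropic modulo both $q_1$ and $q_2$. This set is stable under $G_K$.

We also fix a prime $p$ dividing $D$, and an integer $r\ge1$ chosen as follows. If $D$ is composite, take $r=1$. Suppose that $D=p$, and let $v\mid p$ be a place of potentially good supersingular reduction. The vectors of $V_p$ with open stabilizer in $G_v$ form a subspace. It contains no isotropic vector, because the kernel of such a vector would be a line as in Definition \ref{exc}. By compactness, we can choose $r$ so that, for all such $v$,
\begin{equation}\label{defr}
u\in L_p\setminus pL_p\ \text{ and }\ p^r\mid Q(u)\quad\Longrightarrow\quad\text{the stabilizer of $u$ in $G_v$ is not open.}
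\end{equation}

Let $F_1$ be the ray class field of $F$ of modulus $2n$, with no infinite part. It is totally real and Galois over $\Q$.

\begin{definition}
A prime $\ell\nmid 2nD\deg\lambda$ is \textbf{auxiliary} if $\ell\equiv3\pmod4$ and $\ell$ splits completely in $F_1$. For each such $\ell$ we write $\ell\OO=\fl\fl'$, and we fix a generator $\varpi_\ell\equiv1\pmod{2n}$ of $\fl$.
\end{definition}

\subsection{The Hilbert modular surface}

Let $N\ge3$ be prime to $2D\deg\lambda$. Consider the abelian surfaces $B$ equipped with an action of $\OO$, an $\OO$-linear polarization of degree $\deg\lambda$, and an $\OO$-linear isomorphism $\eta:A[N]\to B[N]$ respecting the Weil pairings. This moduli problem is represented by a separated scheme of finite type over $K$. The same is true over any ring of $S$-integers or of local integers over which $A$ has good reduction and $N$ is invertible \cite[Chapter 7]{GIT}.

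Let $X_N/K$ be the connected component containing the point $x$ given by $A$ itself, and put $X=X_n$. Each $X_N$ is a smooth, geometrically connected Hilbert modular surface \cite{vdG}. Explicitly, embed $\overline K$ in $\C$ and put $\Lambda=H_1(A(\C),\Z)$ and $H=\Lambda\otimes\Q$. Then
\[
X_N(\C)=\Gamma_N\backslash\DD.
\]
Here $\DD$ is the space of $F\otimes\R$-linear complex structures $J$ on $H\otimes\R$ with $\psi(e,Je)>0$ for $e\ne0$, and $\Gamma_N$ is the principal congruence subgroup of level $N$ in $\mathrm{SL}_\OO(\Lambda)$. We define $L\subset V\subset\End(H)$ as before, so that $L\otimes\Z_q=L_q$.

Let $\ell\nmid N$ be auxiliary and let $B$ be a point of $X_N$. For each cyclic $\OO$-submodule $C\subset B[\fl^2]$ of order $\ell^2$, consider the quasi-isogeny $B\to B/C$ equal to the quotient map divided by $\varpi_\ell$. It preserves the second exterior power over $\OO$ of every Tate module. So it carries the polarization and the level structure of $B$ to structures of the same kind on $B/C$. By strong approximation for $\mathrm{SL}_2$, the new point is again in $X_N$.

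Summing over $C$ defines a finite \'etale correspondence $T_\ell$ on $X_N$ over $K$. These correspondences commute with each other and with change of level.

\begin{definition}
Let $\TT$ be the polynomial ring over $\Z$ in the $T_\ell$, with $\ell$ auxiliary. Let $\HH\subset X(\overline K)$ be the set of points occurring in the zero-cycles $Tx$, for $T\in\TT$.
\end{definition}

\subsection{Special divisors}

\begin{definition}
For $m\ge1$ and $\mu\in\Omega$, let $Z(m,\mu)\subset X_{\overline K}$ be the reduced locus of the points $B$ that have a special endomorphism $u$, not divisible by $p$, with $u^2=m$ and $\eta^{-1}u\eta=\mu$.
\end{definition}

These are divisors of Hirzebruch--Zagier type \cite{HZ}. For $u\in V$ with $Q(u)>0$, the complex structures commuting with $u$ form a smooth curve $\DD_u\subset\DD$, and this curve determines the line $\Q u$. The pullback of $Z(m,\mu)$ to $\DD$ is the sum of the $\DD_u$ over all $u\in L\setminus pL$ with $Q(u)=m$ and $u\equiv\mu\pmod n$. By the definition,
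\[
Z(m,-\mu)=Z(m,\mu),\qquad\sigma Z(m,\mu)=Z(m,\sigma\cdot\mu)\quad\text{for }\sigma\in G_K.
\]
Let $K_\mu$ be the fixed field of the stabilizer of $\{\pm\mu\}$. Then $Z(m,\mu)$ is defined over $K_\mu$. The fixed field of the stabilizer of $\mu$ has the form $K_\mu(\sqrt{d_\mu})$, with $d_\mu\in K_\mu^\times$.

Let $V(A)$ be the rational span of the special endomorphisms of $A_{\overline K}$. The form $Q$ is positive definite on $V(A)$ and has signature $(2,2)$ on $V$. Hence $\dim V(A)\le2$.

\begin{definition}
A positive integer $m$ is \textbf{admissible} if $np^r\mid m$ and $m\notin Q(V(A))$. A \textbf{system} consists of integers $c_m$, which vanish except for finitely many admissible $m$, together with functions $\Psi_\mu\in\overline K(X)^\times$ for $\mu\in\Omega$, such that
\[
\operatorname{div}\Psi_\mu=\sum_mc_mZ(m,\mu),\qquad\Psi_{-\mu}=\Psi_\mu,\qquad\sigma\Psi_\mu=\Psi_{\sigma\cdot\mu}\quad\text{for }\sigma\in G_K.
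\]
\end{definition}

If $m$ is admissible, then $Z(m,\mu)$ does not meet $\HH$. So the functions of a system have no zeros or poles on $\HH$.

\begin{lemma}\label{systems}
There is an integer $g_0$ with the following property. Given $g_0+1$ distinct admissible integers, there is a system supported on them in which some $c_m$ is odd.
\end{lemma}

\begin{proof}
Let $\mu$ run over representatives of the $G_K$-orbits in $\Omega/\pm1$. The group $P=\prod_\mu\Pic(X_{K_\mu})$ is finitely generated, by the theorems of Mordell--Weil and N\'eron--Severi applied to a smooth compactification. Suppose that it has $g_0$ generators. The chosen integers $m$ define a homomorphism $\Z^{g_0+1}\to P$ through the classes $(Z(m,\mu))_\mu$. Its image can be generated by $g_0$ elements, so its kernel is not contained in $2\Z^{g_0+1}$. This gives the $c_m$, and functions $\Psi_\mu\in K_\mu(X)^\times$ for the representatives. The other $\Psi_\mu$ are obtained by conjugation.
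\end{proof}

\section{Structure of the proof}\label{structure}

For an elliptic curve over $\Q$ with invariant $j$, the proof of Theorem \ref{elkies} can be summarized as follows.
\begin{enumerate}
\item Take a product $\Psi$ of class polynomials attached to an imaginary quadratic field $\Q(\sqrt d)$, and apply Hilbert reciprocity to $\Psi(j)$ and $d$.
\item A good prime not dividing $d$ has a nontrivial symbol only if it is supersingular.
\item For suitable $d$, an explicit computation shows that the symbol is trivial at the primes dividing $d$ and at any given finite set of primes.
\item For large $d$ in absolute value, the symbol is nontrivial at infinity.
\end{enumerate}

We keep the first two steps. Fix a system. For $T\in\TT$, write $Tx=\sum_yn_yy$ and put
\[
\Psi_\mu(Tx)=\prod_y\Psi_\mu(y)^{n_y}\in K_\mu^\times.
\]
For a place $v$ of $K$, put $k_\mu=K_vK_\mu$ and define
\begin{equation}\label{deff}
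f_v(T)=\sum_\mu\big(\Psi_\mu(Tx),d_\mu\big)_{k_\mu}\in\F_2.
\end{equation}
Here $\mu$ runs over representatives of the $G_v$-orbits in $\Omega/\pm1$, and Hilbert symbols are written additively. The $G_v$-orbits inside the $G_K$-orbit of $\pm\mu$ correspond to the places of $K_\mu$ above $v$. So Hilbert reciprocity in the fields $K_\mu$ gives
\begin{equation}\label{rec}
\sum_vf_v(T)=0\qquad\text{for all }T\in\TT.
\end{equation}

The analogue of step 2 is Proposition \ref{goodprop}. For steps 3 and 4, we have no explicit knowledge of the functions $\Psi_\mu$, and we do not try to compute any individual symbol. We keep the functions fixed and let $T$ vary. At each finite place, $f_v$ is annihilated by a Hecke operator that is nonzero modulo $2$ (Proposition \ref{badprop}). For a suitable system, no such operator annihilates the sum of the real terms (Proposition \ref{realprop}). Therefore (\ref{rec}) must involve infinitely many finite places.

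\section{Study of the good primes}\label{good}

A power of Frobenius can reverse a special endomorphism even when the trace is not zero. The primes $q_1$ and $q_2$ were chosen to rule this out on our divisors.

\begin{lemma}\label{rot}
Let $v\nmid nD$ be a prime of good reduction, with Frobenius $\pi$, and let $\mu\in\Omega$. Suppose that a power of $\pi$ reverses $\mu$. Suppose also that, for $q=q_1$ and $q=q_2$, the class of $\mu$ modulo $q$ lifts to a vector of $L_q$ fixed by a positive power of $\pi$. Then $v$ has trace zero.
\end{lemma}

\begin{proof}
Say $\pi^k\cdot\mu=-\mu$. Let $q\in\{q_1,q_2\}$, and let $W\subset V_q$ be the largest subspace on which $\pi$ has finite order. The eigenvalues of $\pi$ on $W$ are roots of unity of degree at most $4$. Since $q>5$, the order of $\pi$ on $W$ is prime to $q$. So the projector from $W$ onto $W^-=\ker(\pi^k+1)$ preserves $W\cap L_q$. It follows that $\mu$ modulo $q$ belongs to the reduction $P\subset L/q$ of $W^-\cap L_q$.

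By Lemma \ref{frob}, the dimension of $W^-$ is even and is not $4$. So it is $2$, and the eigenvalues of $\pi$ on $W^-$ form a Galois-stable pair $\zeta,\zeta^{-1}$, independent of $q$, with $\zeta^k=-1$. Hence $\zeta$ has order $2$, $4$ or $6$. If the order is $2$, then $v$ has trace zero by Lemma \ref{frob}.

If the order is $4$, take $q=q_1$, and if it is $6$, take $q=q_2$. Then $\pi$ acts on the plane $P$ with determinant one and with no stable line. The form $Q$ has an isotropic vector in $P$, and it is nonzero on $P$ by Lemma \ref{modq}. So either $P$ has exactly one isotropic line, or $P$ is hyperbolic. In both cases an isometry of determinant one stabilizes a line, which is a contradiction.
\end{proof}

\begin{proposition}\label{goodprop}
Fix a system. For all but finitely many finite places $v$, either $v$ has trace zero or $f_v$ vanishes on $\TT$.
\end{proposition}

\begin{proof}
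Let $\mathcal X$ be the closure of $X$ in the moduli scheme over a ring of $S$-integers, where $S$ contains the bad primes of $A$ and the primes dividing $2nD$. Over the $S$-integers of $K_\mu$, let $\mathcal Z_\mu$ be the closure in $\mathcal X$ of the union of the $Z(m,\mu)$ with $c_m\ne0$. After enlarging $S$, each $\Psi_\mu$ is a unit on the complement of $\mathcal Z_\mu$.

Let $v\notin S$ be a prime of nonzero trace. The extension $k_\mu(\sqrt{d_\mu})/k_\mu$ is unramified, since it is contained in $K_v(A[n])$. If it is trivial, the term of $\mu$ in (\ref{deff}) vanishes. Otherwise a power of Frobenius reverses $\mu$, and it is enough to show that $\Psi_\mu(y)$ is a unit in $\overline K_v$ for every $y\in\HH$.

The surface $B$ attached to $y$ has good reduction, so $y$ extends to an integral point of $\mathcal X$. If $\Psi_\mu(y)$ is not a unit, the reduction of $y$ lies on $\mathcal Z_\mu$. Since endomorphisms specialize, the reduction of $B$ then has a special endomorphism $u$ with $\eta^{-1}u\eta=\mu$. By the construction of $\HH$, there is a quasi-isogeny $\phi:A\to B$ that respects the $\OO$-actions and the polarizations, is an isomorphism on the Tate modules at $q_1$ and $q_2$, and induces $\eta$. Then $\phi^{-1}u\phi$ lifts $\mu$ to $L_{q_1}$ and to $L_{q_2}$. It is defined over a finite field, so a positive power of Frobenius fixes it. This contradicts Lemma \ref{rot}.
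\end{proof}

\section{Study of the bad primes}\label{bad}

In this section the system is fixed and $v$ is an arbitrary finite place.

\begin{definition}
The place $v$ is \textbf{negligible} if, for every finite set of primes $\Sigma_0$, there are a finite set $\Sigma$ of auxiliary primes disjoint from $\Sigma_0$ and an operator $U\in\Z[T_\ell:\ell\in\Sigma]$, nonzero modulo $2$, such that
\[
f_v(UT)=0\qquad\text{for all }T\in\Z[T_\ell:\ell\notin\Sigma].
\]
\end{definition}

\begin{proposition}\label{badprop}
Every finite place is negligible.
\end{proposition}

We say that $v$ is \textbf{of the second kind} if $D=p_v$ and $A$ has potentially good supersingular reduction at $v$, and \textbf{of the first kind} otherwise. The two cases of the proposition are Lemmas \ref{first} and \ref{sslemma}.

\subsection{Places of the first kind}

\begin{lemma}\label{cheb}
Let $E$ be a CM quadratic extension of $F$. There are infinitely many auxiliary primes $\ell$ such that $\fl$ and $\fl'$ are inert in $E$. Let moreover $b\geq 0$, and let $\theta\in E$ satisfy $\theta\bar\theta=1$ and not be a root of unity. Then we may also require that the order of $\theta$ modulo some prime of $E$ above $\ell$ be divisible by $2^b$.
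\end{lemma}

\begin{proof}
For $j\ge2$, let $E_j\subset\C$ be generated by $F_1$, the conjugates of $E$ and the $2^j$-th roots of unity. It is a CM field, Galois over $\Q$. Let $c$ denote complex conjugation. Every large prime $\ell$ with Frobenius $c$ in $E_j$ is auxiliary, satisfies $\ell\equiv-1\pmod{2^j}$, and has $\fl$ and $\fl'$ inert in $E$.

Let $\vartheta$ be a $2^j$-th root of $\theta$, so that $\vartheta\bar\vartheta=1$. By Kummer theory, $[E_j(\vartheta):E_j]$ tends to infinity with $j$. So for large $j$ there is $\gamma\in\Gal(\overline\Q/E_j)$ with $\gamma\vartheta=\zeta\vartheta$, where $\zeta$ has order $2^b$. Choose a prime $\mathfrak L$ of the Galois closure of $E_j(\vartheta)$, of large residue characteristic $\ell$, with Frobenius $c\gamma$. Then
\[
\theta^{(\ell+1)/2^j}=\vartheta^{\ell+1}\equiv\bar\zeta\,\bar\vartheta\vartheta=\bar\zeta\pmod{\mathfrak L},
\]
so $2^b$ divides the order of $\theta$ modulo $\mathfrak L$.
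\end{proof}

\begin{lemma}\label{noreverse}
Let $v$ be of the first kind and let $\sigma\in G_v$. There are infinitely many auxiliary primes $\ell$ such that $\sigma$ reverses no isotropic vector of $L/\ell$.
\end{lemma}

\begin{proof}
A vector reversed by $\sigma$ is also reversed by the pro-$2$ part of $\sigma$. So we may assume that $\sigma$ topologically generates a pro-$2$ group. Suppose that the lemma fails. Auxiliary primes are $3$ modulo $4$, so Lemma \ref{modq} gives the following, for every large auxiliary $\ell$:
\begin{equation}\label{star}
\text{for some $a=\pm1$, the element $\sigma$ has eigenvalue $a$ on $A[\fl]$ and eigenvalue $-a$ on $A[\fl']$.}
\end{equation}
The field $F$ acts on the rational character group of the toric part of the semistable reduction. So the reduction of $A$ at $v$ is either potentially toric or potentially good.

Suppose first that it is potentially toric. By uniformization \cite[Chapter III]{FC}, there is a character $\chi:G_v\to\{\pm1\}$ such that $G_v$ acts on both $A[\fl]$ and $A[\fl']$ with semisimplification $\chi\oplus\chi\omega$, where $\omega$ is the cyclotomic character modulo $\ell$. Choose $\ell$ whose Frobenius in $F_1(\sqrt{-1},\sqrt{p_v})$ is complex conjugation. Then $p_v$ is a square modulo $\ell$, so $\omega(G_v)$ has odd order and $\omega(\sigma)=1$. This contradicts (\ref{star}).

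Suppose now that the reduction is potentially good. By \cite[\S2]{SerreTate}, the surface $A$ acquires good reduction $\tilde A$ over a totally ramified extension, and $\sigma$ acts on every $\Lambda_\ell$ with $\ell\ne p_v$ as $\zeta\pi^z$. Here $\pi$ is the Frobenius endomorphism of $\tilde A$, the element $\zeta$ is a geometric automorphism of finite order of the polarized surface $\tilde A$, and $z\in\hat\Z$ is the degree of $\sigma$. Our assumption on $\sigma$ gives $z\in\Z_2\subset\hat\Z$. Both $\zeta$ and $\pi$ belong to the centralizer $\mathcal E$ of $F$ in the geometric endomorphism algebra of $\tilde A$. There are two cases.

\emph{No power of $\pi$ lies in $F$.} Then $\mathcal E$ is a CM quadratic extension $E$ of $F$, and $\theta=\pi/\bar\pi$ is not a root of unity. Take $\ell$ large as in Lemma \ref{cheb}. Then $A[\fl]$ and $A[\fl']$ are lines over the corresponding residue fields of $E$. So (\ref{star}) says that $\zeta\pi^z$ is congruent to $a$ modulo $\fl$ and to $-a$ modulo $\fl'$. If $z=0$, then $\zeta^2\equiv1\pmod\ell$, so $\zeta=\pm1$, which is incompatible with the two congruences. If $z\ne0$, let $w$ be the order of $\zeta$. Then $\pi^{wz}\equiv\bar\pi^{wz}$, that is, $\theta^{wz}\equiv1\pmod\ell$. This is false for the primes given by Lemma \ref{cheb} with $b>\ord_2(wz)$.

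\emph{A power of $\pi$ lies in $F$.} Then a power of $\pi$ is rational, $\tilde A$ is supersingular, and $\mathcal E$ is a totally definite quaternion algebra over $F$. Up to a scalar in $\Z_\ell^\times$, the element $\sigma$ acts as $\gamma=\zeta\pi^{z_0}\in\mathcal E$, for an integer $z_0\ge0$ independent of $\ell$. If $\gamma\notin F$, apply Lemma \ref{cheb} to $E=F(\gamma)$. For large $\ell$, the element $\gamma$ then has no eigenvalue in $\F_\ell$ on $A[\fl]$, contradicting (\ref{star}). If $\gamma\in F$, then $\gamma^2=Nv^{z_0}$. Since $v$ is of the first kind, $D\ne p_v$, and so $\gamma\in\Q$. Thus $\sigma$ is a scalar on $A[\ell]$, which again contradicts (\ref{star}).
\end{proof}

\begin{lemma}\label{first}
A place of the first kind is negligible.
\end{lemma}

\begin{proof}
For each $\ell$, the elements of $G_v$ that reverse no isotropic vector of $L/\ell$ form an open set. By Lemma \ref{noreverse} and compactness, there are distinct auxiliary primes $\ell_1,\dots,\ell_s$ such that
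\begin{equation}\label{cover}
\text{no element of $G_v$ reverses an isotropic vector of $L/\ell_i$ for every $i$.}
\end{equation}
We can take them outside $\Sigma_0$ and prime to all $m$ with $c_m\ne0$. Put $N=n\ell_1\cdots\ell_s$ and $U_0=T_{\ell_1}\cdots T_{\ell_s}$. Let $\Phi_\mu$ be the pullback to $X_N$ of the rational function $y\mapsto\Psi_\mu(U_0y)$ on $X$. We claim that the quaternion algebra $(\Phi_\mu,d_\mu)$ is unramified on $(X_N)_{k_\mu}$.

By purity \cite[Chapter 3]{CTS}, we have to show that $d_\mu$ is a square in the function field of every component of $\operatorname{div}\Phi_\mu$. In other words, if $\sigma\in\Gal(\overline K_v/k_\mu)$ stabilizes a geometric component $Y$ of $\operatorname{div}\Phi_\mu$, we have to show that $\sigma\cdot\mu=\mu$.

Let $B$ be the surface at the geometric generic point of $Y$. There is a quasi-isogeny $\phi:B\to B'$, among those defining $U_0$, such that $B'$ has a special endomorphism $u'$ with class $\mu$ and with $u'^2=m$, where $c_m\ne0$. Thus $Y$ is the image of a curve $\DD_u$, and the special endomorphisms of $B$ form a group $\Z u_0$ of rank one. Let $\nu\in L/N$ be the class of $u_0$. The pair $\{\pm\nu\}$ is determined by $Y$, so
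\[
\sigma\cdot\nu=\pm\nu.
\]

Write $\phi^{-1}u'\phi=\kappa u_0$ with $\kappa\in\Q^\times$. At $q_1$ and $q_2$, the number $\kappa$ is a unit and $\kappa\nu\equiv\mu$. Now let $\ell$ be one of the $\ell_i$. Since $\ell\nmid m$, the endomorphism $u'$ maps the $\fl'$-adic Tate module of $B'$ onto the $\fl$-adic one. Under $\phi^{-1}$, the former is identified with the $\fl'$-adic Tate module of $B$, while the latter is not contained in the $\fl$-adic Tate module of $B$. So $\kappa u_0$ is not integral at $\ell$, and $\ord_\ell\kappa<0$. Hence $\ell$ divides $Q(u_0)=m/\kappa^2$. As $u_0$ is not divisible by $\ell$, the vector $\nu$ is isotropic modulo $\ell$.

By (\ref{cover}), we must have $\sigma\cdot\nu=\nu$. Therefore $\sigma\cdot\mu=\mu$, and the claim is proved.

The group $\Br((X_N)_{k_\mu})[2]$ is a quotient of $H^2_{\text{\'et}}((X_N)_{k_\mu},\Z/2)$. The latter is finite by the Hochschild--Serre spectral sequence, since $k_\mu$ is a local field of characteristic zero. Let $\ell_0$ be a further auxiliary prime outside $\Sigma_0$. The finite \'etale correspondence $T_{\ell_0}$ acts on the product of these finite groups, by pullback followed by corestriction. So there are $0\le a<b$ such that $T_{\ell_0}^b-T_{\ell_0}^a$ acts as zero. Put
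\[
\Sigma=\{\ell_0,\ell_1,\dots,\ell_s\},\qquad U=U_0\,(T_{\ell_0}^b-T_{\ell_0}^a).
\]
If $T$ involves no prime of $\Sigma$, then $Tx$ is defined as a zero-cycle on $X_N$. The symbol $(\Psi_\mu(UTx),d_\mu)_{k_\mu}$ is the value on this cycle of the image of $(\Phi_\mu,d_\mu)$ under $T_{\ell_0}^b-T_{\ell_0}^a$. So it vanishes.
\end{proof}

\subsection{Places of the second kind}

At a place of the second kind, an element of $G_v$ may act as $-1$ on every $V_\ell$ with $\ell\ne p$, and then Lemma \ref{noreverse} fails. Here we use the compactness of the Hecke orbit instead.

\begin{lemma}\label{sslemma}
A place of the second kind is negligible.
\end{lemma}

\begin{proof}
We have $p_v=p$. Choose a finite extension $k$ of $K_v$ over which $A$ has good reduction, $A[n]$ is rational, and Frobenius is a rational scalar. Then $\Gal(\overline k/k)$ acts by scalars on $\Lambda_\ell$ for all $\ell\ne p$. So every point of $\HH$ is defined over $k$, and its surface has good reduction. Let $\mathcal M$ be the moduli scheme of level $n$ over $\OO_k$. The closure $\overline\HH$ of $\HH$ in $\mathcal M(\OO_k)$ is compact and is contained in $X(k)$.

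We first show that $\overline\HH$ does not meet $Z(m,\mu)$ when $m$ is admissible. Let $B$ be a point of $\overline\HH$. For each $j$, the isomorphism class of the $p^j$-torsion, as a Galois module with its $\OO$-action and Weil pairing, is locally constant on $X(k)$. On $\HH$ it is the class of $A[p^j]$. By compactness of the sets of isomorphisms, the $p$-adic Tate modules of $B$ and $A$ are isomorphic with all these structures. If $B$ were on $Z(m,\mu)$, its special endomorphism would give a vector $u\in L_p\setminus pL_p$ with open stabilizer and with $Q(u)=m$. This contradicts (\ref{defr}).

Let $\Delta=p^{2\Z}(1+4p\OO_k)$. This is an open subgroup of finite index in $k^\times$, and every element of $\Delta\cap k_\mu$ is a square in $k_\mu$. By the previous paragraph, the $\Psi_\mu$ define continuous maps $\overline\HH\to k^\times/\Delta$. So there is an $e$ such that they are constant on the fibres of $\HH\to\mathcal M(\OO_k/p^e)$.

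Let $\mathcal F$ be the group of all maps $\HH\to k^\times/\Delta$ that are constant on these fibres. It is finite. Let $\ell\notin\Sigma_0$ be auxiliary. An isomorphism between two points modulo $p^e$ identifies their $\fl^2$-torsion, which is \'etale, and hence identifies the corresponding quotients modulo $p^e$. So $T_\ell$ acts on $\mathcal F$, and there are $0\le a<b$ such that $U=T_\ell^b-T_\ell^a$ annihilates $\mathcal F$. For every $T\in\TT$, we then have $\Psi_\mu(UTx)\in\Delta\cap k_\mu$. Hence $f_v(UT)=0$.
\end{proof}

\section{Study of the real places}\label{real}

The complex places contribute nothing to (\ref{rec}). We write $f_\infty$ for the sum of the $f_\tau$ over the real places $\tau$.

\subsection{A step function}

Let $\tau$ be a real place, with complex conjugation $c\in G_K$. We use the chosen embedding $\overline K\subset\overline K_\tau=\C$ to define $\Lambda$, $H$, $L$ and $\DD$. The involution $c$ acts on $\Lambda$, is $\OO$-linear, and changes the sign of $\psi$. So $H$ has a basis over $F$ with
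\[
ce_1=e_1,\qquad ce_2=-e_2,\qquad\psi_F(e_1,e_2)=1.
\]
In the coordinates (\ref{coord}), we have $c\cdot(z,a,b)=(z,-a,-b)$.

Complex conjugation on $X(\C)$ lifts to the map $J\mapsto-cJc$ on $\DD$. Its fixed points are the complex structures
\[
J_ye_1=ye_2,\qquad J_ye_2=-y^{-1}e_1,
\]
where $y$ runs over the totally positive quadrant of $F\otimes\R$. Let $P(y)\in X(\R)$ be the image of $J_y$. The map $P$ is a local analytic isomorphism. Put $t(y)=yy'/D$. The point $x$ is $P(y_\tau)$, where $J_{y_\tau}$ is the complex structure of $A(\C)$, and we set $t_\tau=t(y_\tau)$.

A vector $(z,a,b)$ commutes with $J_y$ if and only if
\begin{equation}\label{wall}
zy=z'y'\qquad\text{and}\qquad a=t(y)\,b.
\end{equation}

\begin{lemma}\label{rational}
If $t_\tau\in\Q$ for some real place $\tau$, then $A$ has infinitely many primes of trace zero.
\end{lemma}

\begin{proof}
By (\ref{wall}), the vector $(0,t_\tau,1)$ belongs to $V(A)$, and $c$ reverses it. The group $G_K$ acts on $V(A)$ through a finite quotient. By Chebotarev's theorem, infinitely many Frobenius elements have the eigenvalue $-1$ on $V(A)$. Now apply Lemma \ref{frob}.
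\end{proof}

For the rest of this section, we assume that every $t_\tau$ is irrational.

Let $\mathcal R$ be the group ring over $\F_2$ of the multiplicative group $\R_{>0}$. It is an integral domain. By a \textbf{step function} we mean an $\F_2$-valued function $h$ that is defined and locally constant outside a finite subset of $\R_{>0}$. We write $\partial h\in\mathcal R$ for the sum of the points where $h$ jumps.

\begin{definition}
Let $N_\tau\subset\Q^2$ be the lattice of pairs $(a,b)$ with $(0,a,b)\in L$. Let $\Pi_\tau$ be the set of $(a,b)\in N_\tau$ with $a,b>0$ that do not belong to $qN_\tau$ for any prime $q\mid np$.
\end{definition}

\begin{lemma}\label{step}
Fix a system. For $y$ outside the zeros and poles of the $\Psi_\mu\circ P$, count modulo $2$ the pairs $\{\pm\mu\}\subset\Omega$ with $c\cdot\mu=-\mu$ and $\Psi_\mu(P(y))<0$. The result is $s_\tau(t(y))$, where $s_\tau$ is a step function with
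\[
\partial s_\tau=\sum_{(a,b)\in\Pi_\tau}c_{ab}\,[a/b].
\]
\end{lemma}

\begin{proof}
Suppose that $c\cdot\mu=-\mu$. Then $\Psi_\mu$ is defined over $\R$. A vector $u=(z,a,b)$ congruent to $\mu$ is not fixed by $c$, so $(a,b)\ne(0,0)$. If $z\ne0$, then by (\ref{wall}) the curve $\DD_u$ meets the quadrant in at most one point. Such points form a discrete set, and they do not disconnect any open set. If $z=0$, the real locus of the smooth curve $\DD_u$ is the hyperbola $t(y)=a/b$, and a real local equation of $\DD_u$ changes sign across it.

Only finitely many hyperbolas occur, because $a$ and $b$ have bounded denominators and $ab$ takes finitely many values. So the sign of $\Psi_\mu(P(y))$ depends only on $t(y)$. Its jumps are $\sum c_{ab}[a/b]$, where the sum is over the vectors $(0,a,b)\in L\setminus pL$ congruent to $\mu$.

Finally, let $(a,b)\in\Pi_\tau$ with $n\mid ab$. The vector $(0,a,b)$ determines one pair $\{\pm\mu\}\subset\Omega$ reversed by $c$, and exactly one of $\pm(0,a,b)$ is congruent to a given member of that pair. Summing over the pairs gives the formula.
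\end{proof}

Define a ring homomorphism $\beta:\TT\to\mathcal R$ by
\[
\beta(T_\ell)=[\ell^2]+[\ell^{-2}].
\]
Its kernel is $2\TT$, and its image is fixed by the involution $[\rho]\mapsto[\rho^{-1}]$. It is an instance of the Brauer homomorphism of Treumann and Venkatesh \cite{TV}. We write $\beta(T)_\rho$ for the coefficient of $[\rho]$.

\begin{lemma}\label{hecke}
For every $T\in\TT$, we have $f_\tau(T)=\sum_\rho\beta(T)_\rho\,s_\tau(\rho t_\tau)$.
\end{lemma}

\begin{proof}
In (\ref{deff}), only the $\mu$ with $c\cdot\mu=-\mu$ contribute, and each contributes the sign of $\Psi_\mu(Tx)$. Cycles of the form $\xi+\bar\xi$ do not affect these signs, and the Hecke operators preserve such cycles. So it is enough to prove that, modulo such cycles,
\[
T_\ell P(y)=P(\varpi_\ell^2y)+P(\varpi_\ell^{-2}y).
\]
Indeed, $t(\varpi_\ell^{\pm2}y)=\ell^{\pm2}t(y)$.

Since $\ell$ is odd, exactly two of the submodules $C$ defining $T_\ell$ are stable under $c$, namely its two eigenspaces. The others occur in conjugate pairs. Let
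\[
\gamma=\operatorname{diag}(\varpi_\ell,\varpi_\ell^{-1})=\varpi_\ell^{-1}+\tfrac12(\varpi_\ell-\varpi_\ell^{-1})(1+c).
\]
As $\varpi_\ell\equiv1\pmod{2n}$, the element $\gamma$ preserves $\Lambda$ away from $\ell$ and is trivial modulo $n$. The two stable submodules give the lattices $\gamma^{\pm1}\Lambda$. The formula now follows from $\gamma^{-1}J_y\gamma=J_{\varpi_\ell^2y}$.
\end{proof}

\subsection{The choice of the system}

For an admissible integer $m$, put
\[
j(m)=\sum_\tau\ \sum_{\substack{(a,b)\in\Pi_\tau\\ab=m}}\left(\left[\frac a{bt_\tau}\right]+\left[\frac{bt_\tau}a\right]\right)\in\mathcal R.
\]

\begin{lemma}\label{jumps}
The elements $j(m)$, for $m$ admissible, span a subspace of infinite dimension.
\end{lemma}

\begin{proof}
To each real place we attach two pairs, $(N_\tau,t_\tau)$ and $(N_\tau^*,1/t_\tau)$, where $N_\tau^*$ is obtained from $N_\tau$ by exchanging the coordinates. Write $(N_i,t_i)$ for the resulting list, and $\Pi_i$ for the corresponding sets. Then $j(m)$ is the sum of the $[a/(bt_i)]$ over all $i$ and all $(a,b)\in\Pi_i$ with $ab=m$.

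Group the indices according to the class of $t_i$ modulo squares of rational numbers. Since $t_\tau$ is irrational, $t_\tau$ and $1/t_\tau$ lie in different classes. Since $[K:\Q]$ is odd, the number of real places is odd. Hence some class contains an odd number of indices. Let $I$ be the set of these indices.

The rescaling $(a,b,t)\mapsto(\kappa a,b/\kappa,\kappa^2t)$, with $\kappa\in\Q_{>0}$, changes neither $ab$ nor $a/(bt)$. So we may assume that the $t_i$ with $i\in I$ have a common value $t_0$. Moreover, if $ab=a_1b_1$ and $a/(bt_0)=a_1/(b_1t_i)$, then $t_i/t_0=(a_1/a)^2$. It follows that the coefficient of $[a/(bt_0)]$ in $j(ab)$ is the number of $i\in I$ with $(a,b)\in\Pi_i$.

For $i\in I$, let $a_i>0$ generate the group $\{a:(a,0)\in N_i\}$. Let $a_0>0$ be a common integer multiple of the $a_i$. Write $a_0/a_i=k_i\delta_i$, where $k_i$ is prime to $np$ and every prime factor of $\delta_i$ divides $np$. Since $I$ has odd cardinality, some value $\delta$ is taken by an odd number of the $\delta_i$. Put $a=a_0/\delta$.

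Let $b$ be a positive integer such that $np^r\mid ab$ and $(0,b)\in npN_i$ for all $i\in I$. Then $(a,b)\in\Pi_i$ if and only if $a/a_i$ is an integer prime to $np$, that is, if and only if $\delta_i=\delta$. So $[a/(bt_0)]$ occurs in $j(ab)$, provided that $ab$ is admissible.

Since $V(A)$ is definite of dimension at most $2$, there are infinitely many primes $q_0$ at which all the nonzero values of $Q$ on $V(A)$ have even valuation. Fix a large one. There are infinitely many $b$ as above with $\ord_{q_0}(ab)=1$, and for these $ab$ is admissible. Thus infinitely many points of $\R_{>0}$ occur in the $j(m)$, which proves the lemma.
\end{proof}

\begin{proposition}\label{realprop}
There is a system with the following property. For every $U\in\TT$ that is nonzero modulo $2$, there are arbitrarily large auxiliary primes $\ell_1,\ell_2$ with $f_\infty(UT_{\ell_1}T_{\ell_2})=1$.
\end{proposition}

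\begin{proof}
By Lemma \ref{jumps}, there are $g_0+1$ admissible integers $m$ for which the $j(m)$ are linearly independent. Take the system given by Lemma \ref{systems}, and put
\[
g(\rho)=\sum_\tau\big(s_\tau(\rho t_\tau)+s_\tau(t_\tau/\rho)\big).
\]
By Lemma \ref{step}, $\partial g=\sum_mc_mj(m)$, and this is not zero.

Given $U$, consider the step function
\[
h(\rho)=\sum_\kappa\beta(U)_\kappa\,g(\kappa\rho).
\]
Since $\beta(U)$ is fixed by inversion, $\partial h=\beta(U)\,\partial g$. This is nonzero because $\mathcal R$ is a domain. So there is an open interval on which $h$ differs from its value at large arguments.

By Lemma \ref{hecke}, and again by the symmetry of $\beta(U)$,
\[
f_\infty(UT_{\ell_1}T_{\ell_2})=h(\ell_1^2/\ell_2^2)+h(\ell_1^2\ell_2^2).
\]
The auxiliary primes have positive natural density among the primes. So we can choose $\ell_1$ and $\ell_2$ arbitrarily large with $\ell_1^2/\ell_2^2$ in that interval, and then the right-hand side is $1$.
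\end{proof}

\section{Proof of Theorem \ref{Thm1}}\label{pf1}

\begin{proof}[Proof of Theorem \ref{Thm1}]
Suppose that $A$ has only finitely many primes of trace zero. By Lemma \ref{rational}, every $t_\tau$ is irrational. Take the system of Proposition \ref{realprop}. By Proposition \ref{goodprop}, there is a finite set $S$ of finite places such that $f_v$ vanishes on $\TT$ for every finite place $v\notin S$. So (\ref{rec}) becomes
\begin{equation}\label{final}
f_\infty(T)=\sum_{v\in S}f_v(T)\qquad\text{for all }T\in\TT.
\end{equation}

Apply Proposition \ref{badprop} to the places of $S$, one after another. We obtain pairwise disjoint finite sets $\Sigma_v$ and operators $U_v\in\Z[T_\ell:\ell\in\Sigma_v]$, nonzero modulo $2$, such that $f_v(U_vT)=0$ whenever $T$ involves no prime of $\Sigma_v$. The product $U=\prod_{v\in S}U_v$ is nonzero modulo $2$.

By Proposition \ref{realprop}, there are auxiliary primes $\ell_1,\ell_2$ outside all the $\Sigma_v$ with $f_\infty(UT_{\ell_1}T_{\ell_2})=1$. On the other hand, $f_v(UT_{\ell_1}T_{\ell_2})=0$ for every $v\in S$. This contradicts (\ref{final}).
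\end{proof}

\section{Proof of Theorem \ref{Thm2}}\label{pf2}

It remains to see when the prime $p$ can be exceptional for a surface over $\Q$.

\begin{lemma}\label{overQ}
Let $A/\Q$ have real multiplication by $F=\Q(\sqrt p)$, and suppose that the prime $p$ is exceptional. Then $p\not\equiv3\pmod4$, and $A$ is not semistable at $p$.
\end{lemma}

\begin{proof}
Put $F_p=F\otimes\Q_p$, and let $W\subset H_p$ be an $F_p$-line with open stabilizer. Over a large finite extension of $\Q_p$, the representation $W$ is crystalline, of dimension $2$ over $\Q_p$, and both its slopes are $1/2$. By weak admissibility \cite{Fontaine}, its Hodge--Tate weights are $0$ and $1$. So $W$ singles out the embedding $F_p\to\overline\Q_p$ that has weight $1$.

An element of $\Gal(\overline\Q_p/\Q_p)$ that moves $\sqrt p$ sends $W$ to a line which singles out the other embedding. The characters on these two lines differ on every open subgroup, so there is no third line with open stabilizer. Therefore $H_p$ is induced from a character $\chi$ of $\Gal(\overline\Q_p/\Q_p(\sqrt p))$ with values in $F_p^\times$.

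Let $\varepsilon$ be the quadratic character of $\Q_p(\sqrt p)/\Q_p$. It occurs in $\End(H_p)$ and it is ramified, so $H_p$ is not crystalline. Hence $A$ does not have good reduction at $p$. Since its reduction is potentially good, it is not semistable.

Finally, the determinant of $H_p$ over $F_p$ is the cyclotomic character. By local class field theory, it is also the product of $\varepsilon$ with the restriction of $\chi$ to $\Q_p^\times$. Evaluating at $p$ gives
\[
1=\varepsilon(p)\,\chi(\sqrt p)^2.
\]
If $p\equiv3\pmod4$, then $\varepsilon(p)=-1$ and $-1$ is not a square in $F_p$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm2}]
The field $F$ is real, since $f$ has trivial character. Let $A/\Q$ be the quotient of $J_0(N)$ attached to $f$. It is an abelian surface with real multiplication by $F$, and $a_q=a_q(f)$ for every prime $q\nmid N$. It is semistable at every prime whose square does not divide $N$. If $A$ had an exceptional prime $p$, then by Lemma \ref{overQ} the discriminant of $F$ would be a power of $p$ and $p^2$ would divide $N$. This is excluded, so Theorem \ref{Thm1} applies.
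\end{proof}

\begin{example}
The curve $X_0(23)$ has genus $2$, and its Jacobian is attached to a newform with coefficient field $\Q(\sqrt5)$. By Theorem \ref{Thm2}, the curve $X_0(23)$ has exactly $q+1$ points over $\F_q$ for infinitely many primes $q$.
\end{example}

\end{document}
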